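\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=16cm,totalheight=24cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}^1}
\newcommand{\CG}{\mathcal C_{\Gamma,\theta}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Area}{Area}

\title[Circle patterns on arbitrary hyperbolic surfaces]{Circle patterns with prescribed conformal structure on arbitrary hyperbolic surfaces}
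\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a hyperbolic surface of any topological type carrying a bounded Delaunay circle pattern. We consider all bounded patterns on complex projective surfaces with the same combinatorics and angles. We prove that the forgetful map from this space to the Teichm\"uller space of $S$ is always onto. It is an analytic diffeomorphism when $S$ has subexponential growth; the closed case is the Kojima--Mizushima--Tan conjecture for Delaunay patterns. On the disk the map need not be injective, even for the lift of a pattern in genus two.
\end{abstract}

\maketitle
\tableofcontents

\section{Main statements}

\subsection{The KMT conjecture}

Suppose first that $S$ is closed, oriented and of genus $g\geq2$. Fix an admissible weighted graph $(\Gamma,\theta)$ in the sense of \cite{S1}. Let $\CG$ be the space of $\CP$-structures on $S$ together with a Delaunay circle pattern of combinatorics $\Gamma$ and intersection angles $\theta$. The following result extends work of Bonsante and Wolf \cite{BW} on circle packings.

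\begin{theorem}[Schlenker \cite{S1}]\label{tm:S}
$\CG$ is an analytic manifold of dimension $6g-6$, and its map to the space of $\CP$-structures is a Lagrangian immersion.
\end{theorem}

The conjecture of Kojima, Mizushima and Tan \cite{KMT}, as extended to patterns in \cite{SY}, says that the forgetful map $\pi:\CG\to\cT_S$ to Teichm\"uller space is a homeomorphism. Schlenker and Yarmola \cite{SY} proved that $\pi$ is proper, and Lam \cite{L1} treated tori. A recent preprint of Li and Xiang \cite{LX} gives a proof for triangulated circle packings on closed surfaces.

Schlenker \cite[Question 5.11]{S2} proposed a version for bounded patterns in the disk, in which a quasisymmetric homeomorphism replaces the conformal structure. Lam \cite{L2} conjectured an analog for the Weil--Petersson class. We study the problem for bounded patterns on all hyperbolic surfaces.

\subsection{Bounded circle patterns}

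Let $X$ be a complete, connected, oriented hyperbolic surface, with universal cover $\HH$. A compatible $\CP$-structure is given by a holomorphic quadratic differential $q$, the Schwarzian derivative of its developing map. A {\em disk} is an open subset of $\HH$ which develops homeomorphically onto a round disk. Given $V\subset X$, with lift $\tilde V$, a disk is {\em empty} if it misses $\tilde V$. Norms and distances are hyperbolic unless stated otherwise.

\begin{definition}[Bounded patterns]
The triple $P=(X,q,V)$ is an {\em $M$-bounded pattern} if $\|q\|_\infty\leq M$, distinct points of $\tilde V$ are at distance at least $1/M$, and every empty disk has diameter at most $M$. It is {\em bounded} if this holds for some $M$, and {\em Fuchsian} if $q=0$.
\end{definition}

The circles of the pattern bound the empty disks having at least three vertices on their boundary. They define the Delaunay decomposition of $X$, with dual graph $\Gamma$ and angles $\theta_e\in(0,\pi)$. The injectivity radius of $X$ is bounded below in terms of $M$.

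\begin{definition}
Let $P_0$ be a bounded pattern on a hyperbolic surface $S$, with data $(\Gamma,\theta)$. A point of $\CG$ is a bounded pattern $P=(X,q,V)$ with an orientation-preserving homeomorphism $S\to X$ which preserves the Delaunay decompositions and angles, and lifts to a quasi-isometry. Two such points are identified if a projective isomorphism of the universal covers matches corresponding vertices. The boundary values of the lift define
$$\pi:\CG\to\cT_S,$$
where $\cT_S$ is the quasiconformal Teichm\"uller space.
\end{definition}

For $S=\HH$ the target is the universal Teichm\"uller space. On a closed surface all Delaunay patterns are bounded, and every admissible weighted graph comes from a Fuchsian pattern \cite{BS}, so we recover the previous space.

\subsection{Existence and uniqueness}

\begin{theorem}\label{tm:onto}
For every hyperbolic surface $S$ and every bounded pattern on it, $\pi:\CG\to\cT_S$ is onto. The patterns lying over a bounded subset of $\cT_S$ are uniformly bounded.
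\end{theorem}

We say that $S$ has {\em subexponential growth} if $r^{-1}\log\sup_{y\in S}\Area B(y,r)\to0$ as $r\to\infty$. Examples are closed surfaces, their abelian and nilpotent covers, and all quasiconformal deformations of these.

\begin{theorem}\label{tm:diffeo}
If $S$ has subexponential growth, then $\CG$ is a real analytic Banach manifold and $\pi$ is an analytic diffeomorphism onto $\cT_S$.
\end{theorem}

The growth hypothesis cannot be dropped.

\begin{theorem}\label{tm:counter}
For every $p>2$ there is a Fuchsian pattern on a closed surface of genus two whose lift $P_0$ to $\HH$ is not isolated in its fiber of $\pi$. It is a limit of other patterns $(\HH,q,V)$ with the same combinatorics and angles, for which $|q|\in L^p$ and the displacements of the vertices are in $\ell^p$.
\end{theorem}

So in the universal version of the conjecture, existence holds and uniqueness fails. The construction does not apply to $p=2$, the exponent in Lam's conjecture. We do not determine which surfaces of exponential growth satisfy uniqueness.

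\subsection{Closed surfaces and hyperbolic ends}

For closed $S$, Theorem \ref{tm:diffeo} shows that the immersion of Theorem \ref{tm:S} is an embedding. Its image is the graph of an analytic section of $T^*\cT_S$, which is exact because the image is Lagrangian. In the polyhedral language of \cite{S1}, each conformal structure at infinity is realized by exactly one pair consisting of a hyperbolic end and an ideal polyhedral surface with data $(\Gamma,\theta)$.

\section{Arguments}

\begin{enumerate}
\item In Section \ref{sc:linear} we bound a deformation at fixed conformal structure by the variation of its angles, in $\ell^2$. The scheme is that of Li and Xiang \cite{LX}. A Hermitian form is positive on variations of $q$, by an integration by parts related to \cite{SW,S3}. It is negative on motions of the vertices, by deleting vertices and using mass transport. On the sphere the second sign goes back to David and Eynard \cite{DE}. We carry this out for arbitrary angles and topology, with uniform constants. Exponential weights, as in \cite{CT}, then give bounds in $\ell^1$ and $\ell^\infty$ under subexponential growth.
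\item Section \ref{sc:apriori} gives an a priori estimate in the universal cover, with no assumption on the group. As in \cite{BH}, we look at a point of almost maximal displacement. We then use a length--area argument for the Thurston metric.
\item These two steps make $\pi$ a covering under subexponential growth. In Section \ref{sc:global} we connect every pattern to a Fuchsian one by adding vertices. Existence in general follows by approximation with closed surfaces.
\item In Section \ref{sc:counter} we express the derivative of $\pi$ at a Fuchsian pattern through a finite element approximation error. For a suitable mesh it is close to an operator which only sees the values of a quadratic differential on a discrete set. Seip's density theorems show that this operator is onto and has a kernel.
\end{enumerate}
Unless stated otherwise, $c$ and $C$ are positive constants depending only on $M$.

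\section{Background material}

\subsection{The Thurston metric and bending}

We refer to \cite{KP} for the following. The developing map is injective on the union of two intersecting disks, and this union is never the whole sphere. Let $W\subset\tilde V$ and $y\in\HH$, and choose a projective coordinate $k$ with $k(y)=\infty$. The union of the disks containing $y$ and missing $W\setminus\{y\}$ develops injectively onto the complement of a compact convex set $K_y(W)$.

For $y\notin W$, the exterior of the smallest circle enclosing $K_y(W)$ is the {\em maximal disk at $y$}. Its Poincar\'e metric at $y$ defines the Thurston metric of $\HH\setminus W$. We write $h$ for this metric when $W=\emptyset$, and $h_V$ when $W=\tilde V$. Both are $C^{1,1}$, with curvature in $[-1,0]$. The hyperbolic metric is at most $h$, we have $h\leq h_V$, and $|q|\leq\frac32h$ by the Kraus--Nehari inequality. If $z$ identifies the maximal disk at $y$ with the unit disk and $z(y)=0$, then $\{|z|<1/4\}$ contains the Thurston ball at $y$ of a universal radius.

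The maximal disks define a measured lamination, given near $y$ by the bending of the convex hull of $K_y(W)$. For $W=\emptyset$, let $d_\lambda(y,y')$ be the measure of the leaves separating $y$ from $y'$. This is the pull-back of the distance on a real tree. For $W=\tilde V$ we get likewise a pseudo-distance $d_\theta$ on the universal cover of $\HH\setminus\tilde V$. We use two facts.
\begin{itemize}
\item[(B1)] Every disk has $d_\lambda$-diameter at most $2\pi$, and every empty disk has $d_\theta$-diameter at most $2\pi$.
\item[(B2)] For all $r,\epsilon>0$ there is $R$ with the following property. If $d_h(y,\tilde V)\geq R$, then $h_V\leq(1+\epsilon)h$ and $|d_\lambda-d_\theta|\leq\epsilon$ on $B_h(y,r)$.
\end{itemize}
For (B1), the maximal disks containing a given point form a connected family and meet pairwise. So the bending between two of them is at most their angle, which is at most $\pi$ \cite{EM,BC}. For (B2), normalize $K_y(\emptyset)$ to have circumradius $1$. Points at a definite Euclidean distance from it are at bounded $h$-distance from $y$, so $K_y(\tilde V)$ is close to $K_y(\emptyset)$. The same holds throughout the ball, and the metric and bending measure depend continuously on the convex set \cite{EMM}.

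\subsection{Delaunay triangulations}

For a bounded pattern, $(X\setminus V,h_V)$ consists of an ideal hyperbolic polygon for each circle and a {\em crescent} for each edge $e$. The crescent is a flat strip of width $\theta_e$. We cut the polygons into ideal triangles by diagonals of angle $0$, and draw each other edge as the middle line of its crescent. This is a {\em Delaunay triangulation}. Each of its {\em cells} is an ideal triangle with three half-crescents, and lies in the closed circumscribed disk.

The set $K_v(\tilde V)$ is a polygon whose corners are the neighbors of $v$, with exterior angles $\theta_e$. For a finite nonempty $W\subset\tilde V$, let $\theta(\partial W)$ be the total angle of the edges leaving $W$. Then
\begin{equation}\label{eq:rivin}
\theta(\partial W)\geq2\pi,\quad\text{with equality only if }|W|=1.
\end{equation}
Rivin's argument \cite{Ri} applies: a dual cycle around at least two vertices gives a closed geodesic on the ideal polyhedral surface. It develops to a closed polygon in $\mathbb H^3$ with exterior angles at most $\theta_e$, and Fenchel's theorem concludes.

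\subsection{Limits and deformations}\label{ssc:limits}

A sequence of $M$-bounded patterns with base points has a subsequence along which the deck groups converge geometrically, and $q$ and $\tilde V$ converge on compact sets. This {\em pointed limit} is $M$-bounded, and empty disks, crescents and angles converge. Hence degrees and shapes of triangles are uniformly controlled, and uniformly small perturbations of a bounded pattern are bounded.

A disk which is not relatively compact contains infinitely many vertices. Otherwise a smaller disk, tangent to it at an ideal point, would be empty and unbounded.

Let $\cM$ be the space of marked bounded patterns with labelled vertices and arbitrary angles. Simultaneous uniformization makes it a complex Banach manifold over $\cT_S$. The coordinates along a fiber are a bounded quadratic differential and a bounded displacement of the vertices. Fix a Delaunay triangulation of $P$, with edge set $E$. The logarithms of its cross-ratios are holomorphic and uniformly bounded on a ball of radius $c$ around $P$. They therefore define a holomorphic map to $\ell^\infty(E)$, whose imaginary part gives the angles $\Theta$. By Delaunay's local criterion, $\CG$ is given near $P$ by $\Theta=\theta$.

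\subsection{Two integral operators}\label{ssc:op}

Let $Q^p$ be the space of holomorphic quadratic differentials on $X$ with pointwise norm in $L^p$, and let $p'$ be the conjugate exponent. The Bergman projection $\mathcal P$ onto holomorphic quadratic differentials has a kernel of size $O(e^{-2d})$ on $\HH$. In the unit disk, put
$$\mathcal K\mu(z)=-\frac1\pi\int\frac{\mu(\zeta)}{\zeta-z}\Big(\frac{1-|z|^2}{1-\bar z\zeta}\Big)^3d^2\zeta .$$
This M\"obius invariant operator sends Beltrami differentials to vector fields. Its kernel is integrable, so it is bounded on every $L^p(X)$. Cauchy's formula gives $\mathcal K\bar\partial U=U$ when $U$ and $\bar\partial U$ are bounded. Differentiating gives $\bar\partial\mathcal K\mu=\mu$ when $\mu$ annihilates $Q^1$.

\section{Infinitesimal rigidity at fixed conformal structure}\label{sc:linear}

\subsection{Variation of the cross-ratios}

Fix an $M$-bounded pattern and a Delaunay triangulation. Sums over $V$ and $E$ are taken on $X$, each term being computed on a lift in projective charts.

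Let $u=(\phi,Z)\in\cU^p:=Q^p\oplus\ell^p(V)$, with $Z_v\in T_vX$. Choose a holomorphic vector field $\nu$ on $\HH$ with $\nu'''=\phi$. The developed vertex $z_v$ moves with velocity $\nu(z_v)+Z_v$. For a triangle $f$, let $m_f$ be the M\"obius field with these velocities at its vertices. The fields $u_f=m_f-\nu$ are equivariant and independent of $\nu$. If $f$ and $f'$ lie to the left and right of $e=vw$, then
$$u_f-u_{f'}=x_e\,\xi_{vw},\qquad \xi_{vw}=\frac{(z-z_v)(z-z_w)}{z_v-z_w}\,\partial_z .$$
The number $x_e=x_e(u)$ is the variation of the logarithm of the cross-ratio. So the variation of $\Theta$ is
$$\cD u=\im x(u).$$
Each $x_e$ is a uniformly bounded linear form in the restriction of $u$ to a bounded neighborhood of $e$. Thus $x(u)$ belongs to
$$\cX^p=\Big\{x\in\ell^p(E,\mathbb C):\sum_{e\ni v}x_e=0\text{ for all }v\Big\}.$$

For $x\in\cX^p$, choose numbers $\alpha_{f,v}$ on the corners with $\alpha_{f,v}-\alpha_{f',v}=x_e$. They are unique up to a constant at each vertex. For $y\in\cX^{p'}$, set
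$$\omega(y,x)=\sum_{e=vw}y_e(\alpha_{f,v}+\alpha_{f,w}).$$
The bracket is unchanged if $f$ is replaced by $f'$. Averaging the two choices and summing by parts around each vertex shows that $\omega$ is skew. For $x=x(u)$ we can take $\alpha_{f,v}=u_f'(v)$. Integrating $u_f'''\xi_{vw}=-\phi\,\xi_{vw}$ by parts along $e$ gives
\begin{equation}\label{eq:omega}
\omega(y,x(u))=\sum_vR_v(y)Z_v-\sum_{e=vw}y_e\int_v^w\phi\,\xi_{vw},\qquad R_v(y)=\sum_{e=vw}y_e\,\xi_{vw}''.
\end{equation}
The field $\sum_{e=vw}y_e\xi_{vw}$ has a double zero at $v$, so it vanishes exactly when $R_v(y)=0$. In particular $R_v(x(u))=0$.

\begin{lemma}\label{lm:glue}
Let $1\leq p\leq\infty$.
\begin{enumerate}
\item $\|u\|_p\leq C\|x(u)\|_p$ for all $u\in\cU^p$.
\item If $y\in\cX^p$ is $\omega$-orthogonal to $x(\cU^{p'})$, then $y\in x(\cU^p)$.
\item If $p>1$ and $\cD$ is bounded below on $\cU^{p'}$, then $\cD$ maps $\cU^p$ onto the real subspace $\cX^p_\R$.
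\end{enumerate}
\end{lemma}

\begin{proof}
Take a uniform equivariant partition of unity $(\chi_f)$ subordinate to neighborhoods of the cells.

(1) Put $U=\sum\chi_fu_f$. Both $\bar\partial U$ and $U-u_f$ are locally bounded by $x(u)$. Section \ref{ssc:op} bounds $U$, and hence the $u_f$. Cauchy's estimates then bound $Z_v=u_f(v)$ and $\phi=-u_f'''$.

(2) By \eqref{eq:omega}, all $R_v(y)$ vanish. So there are M\"obius fields $m_f$ on $\HH$ with jumps $y_e\xi_{vw}$. Put $m=\sum\chi_fm_f$. Then $\mu=\bar\partial m$ descends to $X$ and lies in $L^p$. Apply Stokes' formula to $\phi\,(m-m_f)$ on each cell. With \eqref{eq:omega}, it shows that $\mu$ annihilates every $\phi\in Q^1\subset Q^{p'}$. So $\nu=m-\mathcal K\mu$ is holomorphic. The fields $m_f-\nu$ define $u\in\cU^p$ with $x(u)=y$.

(3) A bounded linear form on $\cX_\R^{p'}$ is given by some $L\in\ell^p(E)$. It equals $\omega(\cdot,s)$, where $s\in\cX^p_\R$ has corner values $\alpha_{f,v}=\frac12(L_{vw}+L_{vw'}-L_{ww'})$ for $f=vww'$. Given $t\in\cX_\R^p$, the Hahn--Banach theorem therefore provides a real $s$ with
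$$\omega(s,\im x(u))=-\omega(t,\re x(u))\quad\text{for all }u\in\cU^{p'}.$$
The complex linear form $\omega(s+it,x(\cdot))$ has zero imaginary part, so it vanishes. Apply (2) to $s+it$.
\end{proof}

\subsection{A Hermitian form}

For $x\in\cX^2$ put $H(x)=\frac1{2i}\omega(x,\bar x)$.

\begin{lemma}\label{lm:plus}
$H(x(\phi,0))\geq c\|\phi\|_2^2$.
\end{lemma}

\begin{proof}
Write $a=x(\phi,0)$ and $h_V=e^{2\varphi}|dz|^2$. Let $\kappa=1$ on the ideal triangles and $\kappa=0$ on the crescents. On the cell $f$ put $\beta=u_f'+2\varphi_zu_f$ and $\eta=\beta\bar u_fe^{2\varphi}dz$. Since $\beta_{\bar z}=\frac\kappa2e^{2\varphi}u_f$, we have
$$d\eta=2i\big(|\beta|^2+\tfrac\kappa2|u_f|_{h_V}^2\big)\,dA_{h_V}.$$
Along $e=vw$ use the coordinate $\zeta$ with $\xi_{vw}=\partial_\zeta$, and write $u_f=U\partial_\zeta$. In the crescent $\beta=U'$, so $\eta$ jumps by $\bar a_e\,dU$ across $e$. The function $U$ tends to $u_f'(v)$ at $v$ and to $-u_f'(w)$ at $w$.

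The vertices give no boundary terms. Indeed $|u_f|_{h_V}$ and $\beta$ are bounded, the spikes of the triangles have width tending to $0$, and $\beta\to0$ in the crescents. Stokes' formula on each cell thus gives
$$H(a)=\int_X\big(|\beta|^2+\tfrac\kappa2|u_f|_{h_V}^2\big)\,dA_{h_V}.$$
Take a box in the coordinate $\zeta$ which crosses the crescent and reaches a definite distance into both triangles. On each half of it, the integral controls $U'$ everywhere and $U$ on a definite portion. The Poincar\'e and trace inequalities then bound the jump $a_e$. So $H(a)\geq c\|a\|_2^2$, and Lemma \ref{lm:glue} concludes.
\end{proof}

\begin{lemma}\label{lm:minus}
$-H(x(0,Z))\geq c\|Z\|_2^2$.
\end{lemma}

\begin{proof}
We may assume that $Z$ has finite support in $V$. Put $b=x(0,Z)$ and $G=-H(b)$.

{\em Step 1: a formula for $G$.} Choose equivariantly, at each $v$, a chart $z$ centered at $v$ with unit derivative, and put $k=1/z$. A vertex with coordinate $k$ has a velocity $\dot k$; set $\gamma(k)=Z_vk^2+\dot k$. Let $k_j$ be the neighbors of $v$ in positive order. They go clockwise around $K_v(\tilde V)$. We have $\xi''_{vj}=-2k_j$, and on the triangle $(v,j,j+1)$
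$$m_f'(v)=-\frac{\gamma(k_{j+1})-\gamma(k_j)}{k_{j+1}-k_j}.$$
Two summations by parts give $R_v(\bar b)=4i\int_0^{2\pi}\overline{\gamma(k(\tau))}e^{2i\tau}d\tau$, where $k(\tau)$ is the support point of $K_v(\tilde V)$ in the direction $e^{i\tau}$. By \eqref{eq:omega}, $G=\sum_{v\in V}G_v(\tilde V)$, where
$$G_v(W)=2\re\Big(Z_v\int_0^{2\pi}\overline{\gamma(k(\tau))}\,e^{2i\tau}d\tau\Big).$$

We use this formula for every $W\subset\tilde V$ containing $v$, with $k(\tau)$ the support point of $K_v(W)$. For almost every $\tau$ this point is either a point of $W$ or an ideal point of the corresponding half-plane. Ideal points are given velocity $0$. We put $G_v(W)=0$ if $v\notin W$.

The integrands are uniformly bounded. Indeed $k(\tau)$ is bounded. Moreover a disk of definite size around a vertex $k(\tau)$ develops to a round disk which omits $\infty$ and does not contain $K_v(\emptyset)$, and this bounds $\dot k$.

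{\em Step 2: inserting a vertex.} For $o\in\tilde V\setminus W$ put
$$\Delta_o(W)=\sum_{v\in\tilde V}\big(G_v(W\cup\{o\})-G_v(W)\big).$$
We claim that $\Delta_o(W)\geq0$. Suppose also that a relatively compact disk contains $o$, and that its closure meets $W$ exactly in a triple $T$ of boundary points. We claim that then
\begin{equation}\label{eq:insert}
\Delta_o(W)\geq4\Area(T)\,|Z_o-m_T(o)|^2 .
\end{equation}
Here $m_T$ is the M\"obius field equal to $Z$ on $T$, and the area is that of the triangle $T$ in the coordinate $k$ at $o$.

Consider first a finite set $W$ of moving points on the sphere, for which Step 1 is also valid. With $L_{vw}=(Z_v-Z_w)/(z_v-z_w)$ we have
$$\omega(b,\bar b)=2\sum_{f=vww'}\ \sum_{\rm cyclic}(L_{vw'}-L_{ww'})\bar L_{vw}.$$
The term of a triangle changes sign with its orientation, so $G$ is additive under gluing of ideal polyhedra. Inserting $o$ adds a tetrahedron over each face $T$ visible from $o$. To compute its contribution, subtract $m_T$, which does not change $b$. Only $o$ then moves, and Step 1 gives the right side of \eqref{eq:insert}. Degenerate positions follow by continuity.

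In general, the integrand at $v\neq o$ changes only for those $\tau$ whose half-plane contains $o$. Seen from $o$, these disks are the exteriors of circles which enclose $K=K_o(W)$ and touch it at $v$ and at another point. These $\tau$ form an interval whose length is the exterior angle of $K$ at $v$, and the lengths sum to at most $2\pi$. So the series converges absolutely. It is the same series as for the closure of the set of extreme points of $K$, viewed as a subset of the sphere. By dominated convergence we may suppose that only finitely many of these points move. Moving points are isolated in that set, because vertices are isolated interior points of $\HH$. Approximation by finite subsets now proves both claims.

{\em Step 3: random subsets.} Let $W$ contain each point of $\tilde V$ independently with probability $t$, and put $F(t)=\sum_{v\in V}\mathbb E_tG_v(W)$. Then $F(0)=0$ and $F(1)=G$.

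Fix $v$ and a generic $\tau$. Order the vertices in the half-plane beyond the support line of $K_v(\emptyset)$ by decreasing distance from that line. This gives a sequence, since the smaller half-planes are relatively compact. The integrand depends only on whether $v\in W$ and on the first term of the sequence lying in $W$. The index of that term has a geometric law, so we can differentiate term by term:
\begin{align*}
F'(t)&=\sum_{v\in V}\sum_{o\in\tilde V}\mathbb E_t\big[G_v(W\cup\{o\})-G_v(W\setminus\{o\})\big]\\
&=\sum_{o\in V}\mathbb E_t\,\Delta_o(W\setminus\{o\}).
\end{align*}
The second equality holds because both sides are the same absolutely convergent sum over the orbits of pairs $(v,o)$.

For $t\in[\frac13,\frac23]$, the event in \eqref{eq:insert} has probability bounded below in terms of the number of vertices in the closed disk. So $G$ controls the sum of the right sides of \eqref{eq:insert} over all disks of a given bounded diameter.

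{\em Step 4: the lower bound.} Let $e=vw$ separate $f$ and $f'$, and use the coordinate $k$ at $v$. Each half-plane beyond a support line of $K_v(\emptyset)$ contains infinitely many vertices. So, for small $\epsilon$, each half-plane at distance $\epsilon$ from $K_v(\emptyset)$ contains more vertices than any Delaunay polygon has. Turning these half-planes gives a finite chain of closed disks. The first contains the vertices of $f$, the last contains those of $f'$, and consecutive ones share three vertices.

Move the boundary line of each disk toward $K_v(\emptyset)$ until it meets a vertex. Then rotate it about that vertex until it meets another. This happens before the line reaches $K_v(\emptyset)$, and the closed disk loses no vertex. Counting $v$, each disk now has at least three vertices on its boundary, and it has at least one inside.

The differences $Z_o-m_T(o)$ for one such disk bound the deviation of $Z$ from a single M\"obius field on its vertices. Along the chain they bound $m_f-m_{f'}$, that is, $b_e$. These finitely many quadruples $(T,o)$ persist under perturbation, so pointed limits show that their diameters and the constants are uniform. Hence $G\geq c\|b\|_2^2$, and Lemma \ref{lm:glue} concludes.
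\end{proof}

\subsection{Invertibility}

\begin{proposition}\label{pr:linear}
On every $M$-bounded pattern, $\|u\|_2\leq C\|\cD u\|_2$ for $u\in\cU^2$. If $X$ has subexponential growth, then $\cD:\cU^\infty\to\cX^\infty_\R$ is an isomorphism. Its inverse is bounded in terms of $M$ and the growth function.
\end{proposition}

\begin{proof}
Put $a=x(\phi,0)$ and $b=x(0,Z)$. By \eqref{eq:omega}, $\omega(a-b,a+b)=2\omega(a,b)=0$. The last two lemmas give
$$c\|u\|_2^2\leq H(a)-H(b)=\re\tfrac1{2i}\omega(a-b,\bar a+\bar b)=-\re\omega(a-b,\cD u)\leq C\|u\|_2\|\cD u\|_2 .$$

Now let $u\in\cU^\infty$, $y\in X$ and $\chi=e^{-\epsilon d(y,\cdot)}$. Subexponential growth makes $\chi u$ square summable. Put $u_\chi=(\mathcal P(\chi\phi),\chi Z)$. Since $\mathcal P\phi=\phi$, the decay of the kernel and Schur's test give $\|u_\chi-\chi u\|_2\leq C\epsilon\|\chi u\|_2$. Since $\cD$ is local, also $\|\cD u_\chi-\chi\cD u\|_2\leq C\epsilon\|\chi u\|_2$. For small $\epsilon$ we obtain $\|\chi u\|_2\leq C\|\chi\cD u\|_2$, and therefore
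$$\sup_{B(y,1)}|u|\leq C\sum_ee^{-\epsilon d(y,e)}|(\cD u)_e| .$$
Using the growth again, $\cD$ is bounded below on $\cU^\infty$ and on $\cU^1$. It is onto by Lemma \ref{lm:glue}.
\end{proof}

\section{A priori estimates}\label{sc:apriori}

\subsection{Statement}

A triangulation of $\HH$ with weights $\theta_e\geq0$ is {\em $M$-regular} if:
\begin{itemize}
\item[(R1)] its cells have diameter at most $M$, and each unit ball meets at most $M$ cells;
\item[(R2)] each non-backtracking dual path with at least $M$ edges has weight at least $1/M$.
\end{itemize}
Delaunay triangulations of $M$-bounded patterns are uniformly regular, since in a pointed limit a path of weight zero stays in one polygon. Regularity is preserved by bi-Lipschitz maps, up to changing $M$.

A dual cycle with $n$ edges has weight at least $cn$. It encloses at most $Cn$ vertices, by the linear isoperimetric inequality of $\HH$. So every finite set $W$ of vertices satisfies
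\begin{equation}\label{eq:cheeger}
|W|\leq C\,\theta(\partial W).
\end{equation}

In this section $P$ is a bounded pattern, {\em with no control on its bound}. We suppose that a homeomorphism $g$ of $\HH$ sends a Delaunay triangulation of $P$, with its angles, to an $M$-regular triangulation.

\begin{proposition}\label{pr:apriori}
If $D=\sup_yd(y,g(y))$ is finite, then $D\leq C$ and $\|q\|_\infty\leq C$.
\end{proposition}

\subsection{Lengths and areas}

\begin{lemma}\label{lm:lip}
For all $y,y'\in\HH$,
$$d_\lambda(y,y')\leq C(1+d(gy,gy'))\qquad\text{and}\qquad d(gy,gy')\leq C(1+d_h(y,y')).$$
\end{lemma}

\begin{proof}
The first bound follows from (B1) and (R1), since each cell lies in a disk.

For the second, identify the maximal disk at $y$ with the unit disk, with $y=0$. Let $W_r$ be the set of vertices in $\{|z|<r\}$ and $n(r)=|W_r|$. The circle $|z|=r$ crosses every crescent leaving $W_r$. So its $h_V$-length is at least $cn(r)$, by \eqref{eq:cheeger}. The density of $h_V$ is at most $2/\rho$, where $\rho$ is the Euclidean distance to the vertices and the unit circle. The inverse distance to a set of $n$ points has integral at most $C\sqrt n$ over the unit disk. Averaging over radii in $[r,\frac{r+r'}2]$, we get for $r<r'\leq\frac34$
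$$n(r)\leq\frac{C(1+\sqrt{n(r')})}{r'-r}\leq\frac18n(r')+\frac C{(r'-r)^2}.$$
Iterate along $r_j=\frac34-2^{-j-2}$. Since $n(\frac34)$ is finite, $n(\frac12)\leq C$.

Averaging again, some circle $|z|=r$ with $\frac14<r<\frac13$ has bounded $h_V$-length. By (R2), the cells it meets are at bounded combinatorial distance from each other. So the image of this circle under $g$, and hence that of its interior, has bounded diameter.
\end{proof}

\begin{lemma}\label{lm:iso}
There is $C_1=C_1(M)$ with the following property. Let $O$ be a ball or half-plane in $\HH$, and let $\Pi$ be a half-plane or all of $\HH$. Let $\Pi'$ be the set of points of $\Pi$ at distance more than $C_1$ from $\partial\Pi$. Suppose that the image under $g$ of $\Omega=O\cap g^{-1}\Pi$ has diameter at most $t$, with $t\geq1$. If $L$ is the $h$-length of $\partial O\cap g^{-1}\Pi$, then
$$\Area_h(O\cap g^{-1}\Pi')\leq Ct(L+t).$$
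\end{lemma}

\begin{proof}
The horocycles in the spikes of the ideal triangles and the segments across the crescents form a partial foliation. Its transverse measure is length along the edges, and $h_V$-area is the product of this measure with length along leaves. By (R2), an arc of a leaf of length $\ell$ has $d_\theta$-length at least $c\ell-C$.

Let $\mathcal B$ be the $R$-neighborhood of $\tilde V$ for $h$. For $R$ large, (B2) applies outside $\mathcal B$. There $h_V\leq2h$, and arcs of leaves of any fixed length project almost isometrically from the tree of $d_\theta$ to the tree of $d_\lambda$. In a tree this local property implies that longer arcs project to quasi-geodesics. By Lemma \ref{lm:lip}, $g$ sends arcs of leaves outside $\mathcal B$, parametrized by length, to uniform quasi-geodesics.

By the same lemma, $\partial g(\Omega)$ is covered by $C(L+t)$ unit balls. Here the short components of $\partial O\cap g^{-1}\Pi$ cause no difficulty, because their images stay near $\partial\Pi$. By the linear isoperimetric inequality, at most $C(L+t)$ cells come within a fixed $h$-distance of $\Omega$. So the part of $\Omega$ lying in $\mathcal B$ or in the ideal triangles has area at most $C(L+t)$. The same bound holds for the length of $\partial\mathcal B\cap\bar\Omega$.

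Through any other point of $O\cap g^{-1}\Pi'$, follow the leaf in both directions until it leaves $\Omega\setminus\mathcal B$. This arc has length at most $Ct$. For $C_1$ large, the Morse lemma prevents both ends from lying on $g^{-1}\partial\Pi$. So one end lies on $\partial O$ or on $\partial\mathcal B$. These arcs therefore have total transverse measure at most $C(L+t)$.
\end{proof}

\subsection{Bounding the displacement}

\begin{proof}[Proof of Proposition \ref{pr:apriori}]
First take $\Pi=\HH$, $O=B(y,r)$ with $1\leq r\leq2$, and $t=2D+4$. Let $\cA(r)=\Area_hO$. The Cauchy--Schwarz inequality gives $L^2\leq C\cA'$, so $\cA\leq Ct(\sqrt{\cA'}+t)$. If $\cA(1)/t^2$ were large, we would get $(-1/\cA)'\geq c/t^2$ on $[1,2]$, which is impossible. Hence
\begin{equation}\label{eq:ball}
\Area_hB(y,1)\leq C(1+D)^2 .
\end{equation}
The density of $h$ is subharmonic and $|q|\leq\frac32h$, so it only remains to bound $D$.

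Suppose that $D$ is large. Choose the upper half-plane model so that $g(i)=ie^{D'}$ with $D'\geq D-1$. Put $O_r=\{|y|<r\}$ and $\Pi_t=\{|y|>e^{D'-t}\}$, for $r\leq3$ and $1\leq t\leq D/2$. If $y\in O_3$ and $gy\in\Pi_t$, then
$$D\geq d(y,gy)\geq d(y,i)+(D'-t)+d(ie^{D'-t},gy)-C .$$
So $O_3\cap g^{-1}\Pi_t$ lies in $B(i,t+C)$, and its image has diameter at most $2t+C$.

Let $\cA(r,t)=\Area_h(O_r\cap g^{-1}\Pi_t)$. Fix $t\in[\sqrt D,D/4]$ and put
$$a_j=1+t^{-2}\cA(3-2^{-j},t+jC_1),\qquad 0\leq j\leq n=\lfloor t/C_1\rfloor .$$
Apply Lemma \ref{lm:iso} to $\Pi_{t+(j+1)C_1}$, at a radius between $3-2^{-j}$ and $3-2^{-j-1}$ where $L^2$ is at most its mean. This gives $a_j\leq C2^{j/2}a_{j+1}^{1/2}$, so $a_0\leq Ca_n^{2^{-n}}$. By \eqref{eq:ball}, $a_n\leq Ct^4e^{2t}$. Therefore
\begin{equation}\label{eq:quad}
\cA(2,t)\leq Ct^2\qquad\text{for }\sqrt D\leq t\leq D/4 .
\end{equation}

The set $g^{-1}\Pi_1$ is connected and unbounded, and it contains $i$. Its intersection with $O_3$ is bounded, so it meets every semicircle $|y|=r$ with $1<r<2$. Near its ends, such a semicircle lies outside every $g^{-1}\Pi_t$.

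Let $t_1,\dots,t_J$ be the powers of $2$ in $[\sqrt D,D/4]$. Each semicircle contains disjoint arcs crossing the regions $g^{-1}(\Pi_{t_j}\setminus\Pi_{t_j/2})$. Their $h$-lengths are at least $ct_j$, by Lemma \ref{lm:lip}. If $\ell_j$ denotes their Euclidean lengths, then $ct_j^2\leq\ell_j\,\partial_r\cA(r,t_j)$ and $\sum\ell_j\leq2\pi$. Hence
$$\sum_jt_j^{-2}\partial_r\cA(r,t_j)\geq c\sum_j\ell_j^{-1}\geq cJ^2 .$$
Integrating over $r\in[1,2]$ and using \eqref{eq:quad} gives $J^2\leq CJ$. This bounds $D$.
\end{proof}

\begin{corollary}\label{cr:proper}
Let $P_0$ be an $M$-bounded pattern.
\begin{enumerate}
\item The patterns of $\CG$ over a ball of radius $r$ about $\pi(P_0)$ are $M'$-bounded, with $M'=M'(M,r)$.
\item A Fuchsian pattern in $\CG$ lies over the ball of radius $C$ about $\pi(P_0)$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Let $\tilde f$ be the lifted marking of $P$, and let $F$ be the Douady--Earle extension of its boundary values. The map $F$ is uniformly bi-Lipschitz \cite{DoE}. The map $g=F\circ\tilde f^{-1}$ is a quasi-isometry fixing the boundary, so Proposition \ref{pr:apriori} applies. It bounds $q$, the diameters of the cells, and the number of vertices in a unit ball. By (B1) and (R2), an empty disk meets boundedly many cells, so its diameter is bounded. So far we have used only the regularity of the triangulation of $P_0$.

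If two vertices were very close, an empty round annulus of large modulus would surround a set $W$ with $2\leq|W|\leq C$. The Thurston metric of $\mathbb C^*$ is $|dz/z|^2$, so the core circle would have $h_V$-length at most $2\pi+o(1)$. This length is at least $\theta(\partial W)$. But $\theta(\partial W)\geq2\pi+c$, by \eqref{eq:rivin} applied to pointed limits of $M$-bounded patterns.

(2) Again only regularity is used. In a Fuchsian pattern $h$ is the hyperbolic metric, so the inverse of the marking is coarsely Lipschitz by Lemma \ref{lm:lip}. An edge with angle at least $c$ has bounded length, because two hyperbolic circles through distant points meet at a small angle. By (R2), for $c$ small these edges cut out polygons with boundedly many sides. So all edges have bounded length, and the marking is a uniform quasi-isometry on vertices. Its boundary values are thus uniformly quasisymmetric.
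\end{proof}

\section{Manifold structure, uniqueness and existence}\label{sc:global}

\subsection{The covering property}

Until Section \ref{ssc:onto} we assume subexponential growth, and constants may depend on the growth function. A bound on the growth passes to pointed limits, and to bi-Lipschitz deformations with controlled loss.

By Proposition \ref{pr:linear} and the implicit function theorem, $\CG$ is near each point the graph of an analytic section over $\cT_S$. By Corollary \ref{cr:proper}, the sizes of these neighborhoods and the derivatives of the sections are uniform over bounded subsets of $\cT_S$. So $\pi$ is a covering. Since $\cT_S$ is contractible \cite{DoE}, {\em each component of $\CG$ maps diffeomorphically onto $\cT_S$}. It remains to prove that $\CG$ is connected.

\begin{lemma}\label{lm:fuchs}
$\CG$ contains at most one Fuchsian pattern.
\end{lemma}

\begin{proof}
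Put $\rho_f=\log\tanh(r_f/2)$, where $r_f$ are the hyperbolic radii. The half-angle subtended at the center of $f$ by its edge with $f'$ is $F_e(\rho_{f'}-\rho_f)-F_e(\rho_{f'}+\rho_f)$. Here $F_e$ is strictly increasing and depends only on $\theta_e$ \cite{BS}. These half-angles sum to $\pi$ around each center.

Let $\delta_f$ be the difference of the $\rho_f$ for two Fuchsian patterns, and suppose $\delta\neq0$. After passing to a pointed limit and possibly exchanging the patterns, $\delta_f=\sup|\delta|>0$ for some $f$. For each neighbor $f'$ we then have $\delta_{f'}-\delta_f\leq0\leq\delta_{f'}+\delta_f$, with at least one strict inequality. So all half-angles at $f$ decrease strictly, a contradiction. Finally, the radii determine the pattern.
\end{proof}

\subsection{Connectedness}

Call a bounded pattern {\em good} if it is joined to a Fuchsian pattern by a path with constant combinatorics and angles. By Lemma \ref{lm:fuchs}, a good pattern is determined by these data and its marked conformal structure. By Corollary \ref{cr:proper}, the path can be chosen uniformly bounded and uniformly Lipschitz. So pointed limits of good $M$-bounded patterns are good.

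\begin{lemma}\label{lm:good}
Goodness is constant along paths in $\cM$.
\end{lemma}

\begin{proof}
It suffices to show that if $P$ is good and $M$-bounded, then every $P'$ within a uniform small distance of $P$ is good.

We first construct a Fuchsian pattern with the data of $P'$. Let $P_F$ be the one with the data of $P$. Draw a Delaunay triangulation of $P'$ with geodesic edges on the vertices of $P_F$. If $P'$ is close enough to $P$, this is a triangulation whose intersection angles are uniformly close to those of $P'$. Indeed, in any pointed limit as $P'$ approaches $P$, it refines the Delaunay decomposition.

A hyperbolic triangle with angles $\alpha_1,\alpha_2,\alpha_3$ contributes $\frac12(\alpha_1+\alpha_2-\alpha_3)$ to the intersection angle at its third side. Leibon \cite{Le} showed that the Jacobian of these three contributions, in the variables $\log\sinh(\ell_j/2)$ given by the side lengths, is symmetric and definite. So the Jacobian of all intersection angles with respect to all edge lengths is local, symmetric and uniformly definite on $\ell^2(E)$. The weights used in Proposition \ref{pr:linear} show that it is uniformly invertible on $\ell^\infty(E)$. A small change of lengths thus produces exactly the angles of $P'$. Their sum at a vertex is the cone angle, which is therefore $2\pi$. This gives the required Fuchsian pattern.

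Its component contains a good pattern $P''$ with the data and conformal structure of $P'$. This pattern is uniformly bounded. It also becomes uniformly close to $P'$ as $P'$ approaches $P$. Otherwise a pointed limit would give two distinct good patterns with the same data and marked conformal structure. The uniform local uniqueness in the implicit function theorem now gives $P''=P'$.
\end{proof}

\begin{lemma}\label{lm:delete}
Let $P=(X,q,V)$ and $P'=(X,q,V')$ be bounded, with $V\subset V'$. If $P'$ is good, so is $P$.
\end{lemma}

\begin{proof}
The set $V'\setminus V$ is a finite union of sets whose points are as far apart in $X$ as we wish. It is enough to treat one such set. Move each of its points $v'$ along a shortest geodesic to $V$, until it is at distance $\eta$ from a vertex $v$. We call $\{v,v'\}$ a pair. The resulting pattern $P_\eta$ is good by Lemma \ref{lm:good}.

As $\eta\to0$, the crescents of $P_\eta$ converge to those of $P$, uniformly in the base point. The corner $v'$ of $K_v$ goes to infinity while the other corners stay bounded, so the angle of the edge $vv'$ tends to $\pi$. Hence the triangulations of $P_\eta$ are uniformly regular.

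Join $P_\eta$ to a Fuchsian pattern, keeping its angles $\theta^\eta$. We apply the parts of the proof of Corollary \ref{cr:proper} which use only regularity. They show that the path can be chosen so that $q$, the diameters of empty disks, and the number of vertices in a unit ball are bounded independently of $\eta$. Two further facts hold along this path.

First, the two points of a pair become uniformly close as $\eta\to0$. Indeed, since empty disks are bounded, the polygon $K_v$ contains a fixed neighborhood of $K_v(\emptyset)$. A corner with exterior angle close to $\pi$ must therefore be far away.

Second, no other vertices become close. Otherwise the annulus argument gives a set $W$ of bounded size, with at least two elements and not a pair, such that $\theta^\eta(\partial W)\leq2\pi+o(1)$. Completing a pair increases $\theta^\eta(\partial W)$ by at most $2\pi-2\theta^\eta_{vv'}=o(1)$. After completing and collapsing all pairs in $W$, we contradict \eqref{eq:rivin} for a pointed limit of $P$.

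So, for small $\eta$, deleting the added points along the path gives a path of bounded patterns from $P$ to a Fuchsian pattern. Apply Lemma \ref{lm:good}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:diffeo}]
Let $(X,q,V)$ be bounded. For the structures $tq$, $0\leq t\leq1$, every disk of diameter at least $1$ contains a ball of a fixed radius. Let $V'\supset V$ be a sufficiently dense separated set. Then $(X,tq,V')$ is a path of bounded patterns starting at a Fuchsian one. By Lemmas \ref{lm:good} and \ref{lm:delete}, $(X,q,V)$ is good. So $\CG$ is connected, by Lemma \ref{lm:fuchs}.
\end{proof}

\subsection{Existence on arbitrary surfaces}\label{ssc:onto}

\begin{proof}[Proof of Theorem \ref{tm:onto}]
The second assertion is Corollary \ref{cr:proper}. For the first, we may assume that $S$ is not closed. Write $P_0=(S,q,V)$, and let $B_n$ be the ball of radius $n$ about a base point of $S$.

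We claim that $B_n$ embeds isometrically in a closed hyperbolic surface $S_n$ with systole at least $c$. It lifts to a convex cocompact cover of $S$. Write the length of each boundary geodesic of the convex core of this cover as $m\ell$, with $m$ an integer and $\ell\in[c,2c]$. Take a two-holed torus with both boundary lengths $\ell$, from a fixed compact family. It has an $m$-fold cyclic cover with two boundary components of length $m\ell$. Join the core to its mirror image by these pieces. Their collars have definite width, so the resulting closed surface has systole at least $c$. If the core is a geodesic, glue one such piece to itself; if it is empty, take any fixed closed surface. In all cases, subgroup separability \cite{Sc} gives a finite cover in which $B_n$ embeds.

On $S_n$ put $q_n=\mathcal P(1_{B_n}q)$. These differentials are uniformly bounded, and $q_n-q$ tends to $0$ uniformly on $B_{n/2}$. Extend $V\cap B_{n/2}$ to a uniformly separated set $V_n$ by adding a sufficiently dense set of points outside $B_{n/4}$. The patterns $(S_n,q_n,V_n)$ are uniformly bounded and have pointed limit $P_0$.

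Represent a point of $\cT_S$ by a Beltrami differential $\mu$. By Theorem \ref{tm:diffeo}, the data of $(S_n,q_n,V_n)$ are realized over the conformal structure given by $1_{B_n}\mu$. These realizations are uniformly bounded, by Corollary \ref{cr:proper}. By Proposition \ref{pr:apriori}, their vertices lie at uniformly bounded distance from the images of $\tilde V_n$ under the corresponding normalized quasiconformal maps of $\HH$. Those maps converge to the one defined by $\mu$. A subsequence of the realizations therefore converges, with its vertex labels and angles, to a point of $\CG$ over $[\mu]$.
\end{proof}

\section{Non-uniqueness on the disk}\label{sc:counter}

\subsection{The pattern}

Fix a closed hyperbolic surface of genus two and three points on it. Let $\Lambda\subset\HH$ be their lift. Seip's density theorems \cite{Se}, see \cite[Chapter 5]{HKZ}, take the following form for $Q^p$, the Bergman space of weight $2p-2$. A cocompact periodic set with $n$ points per unit area has density $2\pi n$. Evaluation on it maps $Q^p$ onto $\ell^p$ if the density is less than $2-1/p$, and is bounded below if the density is greater.

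Our set $\Lambda$ has density $3/2$. Let $\Sigma$ denote evaluation on $\Lambda$. For $2<p<\infty$ we obtain:
\begin{equation}\label{eq:seip}
\Sigma:Q^p\to\ell^p\text{ is onto and not injective, and }\Sigma^*:\ell^p\to(Q^{p'})^*\text{ is onto.}
\end{equation}
The kernel is nonzero because adding one point to $\Lambda$ does not change its density. All duals in this section are real.

For small $r>0$, put $\rho(y)=\max(r^3,\,r-d(y,\Lambda)/10)$. On the closed surface choose a maximal set with $d(v,w)\geq\min(\rho(v),\rho(w))$ for $v\neq w$. Let $P_0$ be the lifted Fuchsian pattern on $X=\HH$; we now draw its edges as geodesics. An empty disk centered at $y$ has radius at most $\rho(y)$. So the triangles have size comparable to $\rho$, and angles bounded below independently of $r$. In this section constants are independent of $r$ unless written $C_r$.

\subsection{Finite elements}

Call a function {\em linear} if it is the restriction of a linear form to the hyperboloid model. Let $I$ be interpolation at the vertices by continuous piecewise linear functions. Put
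$$\langle\psi,\psi'\rangle=\int_{\HH}\nabla\psi\cdot\nabla\psi'+2\psi\psi' .$$
Let $\cH^p$ be the space of real functions whose $H^1$ norms on the translates of a fundamental polygon lie in $\ell^p$. Let $\cW^p\subset\cH^p$ be the subspace of piecewise linear functions, and $\chi_v$ the hat function at $v$.

\begin{lemma}\label{lm:fem}
There is $\delta>0$, independent of $r$, such that the following holds for $|p-2|\leq\delta$. The orthogonal projection $N$ onto $(\cW^2)^\perp$ has norm at most $C$ on $\cH^p$. Moreover $\|\psi\|_{\cH^p}\leq C_r\|(\langle\psi,\chi_v\rangle)_v\|_p$ for $\psi\in\cW^p$.
\end{lemma}

\begin{proof}
For each tile, take the orthogonal projection onto the piecewise linear functions supported in its $1$-neighborhood. Let $A$ be the sum of these projections. It is uniformly bounded on every $\cH^p$ and vanishes on $(\cW^2)^\perp$.

Let $(\eta_j)$ be a fixed periodic partition of unity adapted to the tiles. Any $\psi\in\cW^2$ equals $\sum I(\eta_j\psi)$, and the bound on the angles gives $\sum\|I(\eta_j\psi)\|^2\leq C\|\psi\|^2$. By Cauchy--Schwarz, $A\geq c$ on $\cW^2$. Rescale $A$ so that $A\leq1$.

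The operator $(1-A)^nA$ has norm at most $(1-c)^n$ on $\cH^2$, and at most $C^{n+1}$ on $\cH^1$ and $\cH^\infty$. The spaces $\cH^p$ are retracts of Hilbert-valued $\ell^p$ spaces. By the Riesz--Thorin theorem, these norms therefore decay exponentially on $\cH^p$ for $|p-2|\leq\delta$. The two claims follow from the identities
$$1-N=\sum_{n\geq0}(1-A)^nA=\Big(\sum_{n\geq0}(n+1)(1-A)^nA\Big)A,$$
since $A\psi$ is determined locally by the numbers $\langle\psi,\chi_v\rangle$.
\end{proof}

Write the hyperbolic metric as $e^{2\varphi}|dz|^2$. For a holomorphic field $\nu$ with $\nu'''=\phi$, put $\psi[\nu]=\im(\nu'+2\varphi_z\nu)$. Direct computation gives
$$\Delta\psi[\nu]=2\psi[\nu],\qquad\nabla_z\nabla_z\psi[\nu]=\phi/2i .$$
For a M\"obius field $m$, the function $\psi[m]$ is linear. It vanishes only if $im$ is a Killing field. So the interpolation error $\mathcal E\phi=\psi[\nu]-I\psi[\nu]$ depends only on $\phi$. Define $T:Q^p\to(Q^{p'})^*$ by
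$$T\phi(\phi')=\langle N\mathcal E\phi,\mathcal E\phi'\rangle .$$

\begin{lemma}\label{lm:T}
Let $p>2$ be close enough to $2$. For $r$ small, $T$ is onto and not injective.
\end{lemma}

\begin{proof}
Choose $\nu$ with vanishing $2$-jet at a point of a triangle of size $\rho$. This shows that the $H^1$ norm of $\mathcal E\phi$ on that triangle is at most $C\rho^2\sup|\phi|$.

For $j\in\Lambda$, let $z_j$ be a disk coordinate centered at $j$. Let $\eta_j$ be a cutoff at scale $r$, equal to $1$ on $B(j,20r)$ and supported in $B(j,30r)$. For $t\in\ell^p(\Lambda)$ put $\mathcal E_0t=\sum_j\eta_j\,\mathcal E(t_j\,dz_j^2)$. On $B(j,30r)$, the differential $\phi$ differs from its value at $j$ by $O(r)$ times its local norm. Outside the balls $B(j,10r)$ we have $\rho=r^3$. Summing over triangles gives
$$\|\mathcal E_0t\|_{\cH^p}\leq Cr^2\|t\|_p,\qquad\|\mathcal E\phi-\mathcal E_0\Sigma\phi\|_{\cH^p}\leq Cr^3\|\phi\|_p ,$$
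and the same for $p'$.

The triangle containing $j$ has size comparable to $r$. On it, $\mathcal E_0t$ is a linear function plus $\frac12\im(t_jz_j^2)$ plus higher order terms. Its $H^1$ distance from linear functions is thus at least $cr^2|t_j|$. So $\|N\mathcal E_0t\|_{\cH^2}\geq cr^2\|t\|_2$.

Put $B=r^{-4}\mathcal E_0^*N\mathcal E_0$. We have shown that $c\leq B\leq C$ on $\ell^2$, and that $B$ is uniformly bounded on $\ell^p$ for $|p-2|\leq\delta$. By Riesz--Thorin, $\|1-B/C\|_p\leq1-c$ on a smaller interval of exponents, independent of $r$. Fix $p>2$ in this interval. Then $B$ is uniformly invertible on $\ell^p$, and
$$r^{-4}T=\Sigma^*B\Sigma+O(r).$$
By \eqref{eq:seip}, the first term is onto, with a bound on preimages independent of $r$. So the same is true of $r^{-4}T$ for small $r$. A unit vector of $\ker\Sigma$ has image $O(r)$, so a correction of size $O(r)$ moves it into $\ker T$.
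\end{proof}

\subsection{Deforming the pattern}

\begin{proof}[Proof of Theorem \ref{tm:counter}]
It suffices to treat $p$ close to $2$. Fix $p$ and $r$ as in Lemma \ref{lm:T}. We show that $\cD:\cU^p\to\cX^p_\R$ is onto and not injective.

Use the strip model $|\im\zeta|<\pi/2$, with the edge $e=vw$ equal to $[-l,l]$. Then
$$\xi_{vw}=\frac{\cosh l-\cosh\zeta}{\sinh l},\qquad\xi_{vw}''-\xi_{vw}=-\coth l .$$
The linear function $\psi[\xi_{vw}]$ vanishes on $e$, and its derivative along the left normal is $-\coth l$. So the linear pieces of a continuous piecewise linear function $\psi$ differ across $e$ by $s_e\psi[\xi_{vw}]$, for some real $s_e$. For a test function $\chi$, Green's formula gives
\begin{equation}\label{eq:green}
\langle\psi,\chi\rangle=\sum_es_e\coth l_e\int_e\chi,\qquad\text{and in particular}\qquad\langle\psi,\chi_v\rangle=\sum_{e\ni v}s_e ,
\end{equation}
because $\int_e\chi_v=\tanh l_e$.

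Given $\phi\in Q^p$, apply this to the piecewise linear function $\psi=\psi[\nu]-N\mathcal E\phi$. We obtain $s=s(\phi)$ with $\|s\|_p\leq C_r\|\phi\|_p$. Since $\psi$ is orthogonal to all $\chi_v$, we have $s\in\cX_\R^p$. The field $m=\sum_{e=vw}s_e\xi_{vw}$ has a double zero at $v$ and satisfies $\psi[m]=0$. A Killing field with a double zero in $\HH$ vanishes, so $R_v(s)=0$.

For $\phi'\in Q^{p'}$, the function $\chi=\mathcal E\phi'$ vanishes at the ends of $e$, and $\chi''-\chi=\im\phi'$ along $e$. Integrating against $\xi_{vw}$ gives $\im\int_e\phi'\xi_{vw}=-\coth l\int_e\chi$. By \eqref{eq:green} and \eqref{eq:omega}, for all $(\phi',Z)\in\cU^{p'}$,
\begin{equation}\label{eq:T}
T\phi(\phi')=\sum_es_e\im\int_e\phi'\xi_{vw}=-\omega\big(s(\phi),\cD(\phi',Z)\big).
\end{equation}

{\em The kernel.} Let $0\neq\phi\in\ker T$. By \eqref{eq:T} and complex linearity, $s(\phi)$ is $\omega$-orthogonal to $x(\cU^{p'})$. By Lemma \ref{lm:glue}, $s(\phi)=x(u)$ for some $u\in\cU^p$, and $\cD u=0$ since $s(\phi)$ is real. Suppose that $s(\phi)=0$. Then $N\mathcal E\phi$ solves $\Delta\psi=2\psi$ and tends to $0$ at infinity, so it vanishes. This makes $\psi[\nu]$ linear, contrary to $\phi\neq0$. Hence $u\neq0$.

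{\em Surjectivity.} Since $T$ is onto, \eqref{eq:T} gives $\|\phi'\|_{p'}\leq C_r\|\cD(\phi',Z)\|_{p'}$. Next let $b=x(0,Z)$, with associated M\"obius fields $m_f$. The linear functions $\psi[m_f]$ jump by
$$\re b_e\,\psi[\xi_{vw}]+\im b_e\,\psi[i\xi_{vw}],$$
and the first term vanishes on $e$. So they differ from a function $\psi\in\cW^{p'}$ by terms locally bounded by $\im b$. The jumps $s_e$ of $\psi$ differ from $\re b_e$ by terms of the same kind. Since $\sum_{e\ni v}\re b_e=0$, equation \eqref{eq:green} and Lemma \ref{lm:fem} bound $\psi$, and hence $\re b$, by $C_r\|\im b\|_{p'}$. Lemma \ref{lm:glue} then gives $\|Z\|_{p'}\leq C_r\|\cD(0,Z)\|_{p'}$. Together these bounds show that $\cD$ is bounded below on $\cU^{p'}$. By the same lemma it maps $\cU^p$ onto $\cX^p_\R$.

{\em Integration.} Each cross-ratio depends holomorphically and locally on $(\phi,Z)$, with uniform bounds. So $\Theta-\theta$ is an analytic map from a neighborhood of $0$ in $\cU^p$ to $\cX^p_\R$, with surjective derivative $\cD$ at $0$. By Lyusternik's theorem, it has zeros of the form $tu+o(t)$ for all small $t$, where $u$ is the kernel vector found above. They are bounded patterns on $\HH$ with the combinatorics and angles of $P_0$. Their vertices are displaced by amounts tending to $0$ at infinity, so their markings extend to the identity on the circle. They therefore lie in the fiber of $P_0$, differ from $P_0$ for small $t\neq0$, and converge to it as $t\to0$.
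\end{proof}

\begin{thebibliography}{99}
\bibitem{BH} Y. Benoist and D. Hulin, Harmonic quasi-isometric maps between rank one symmetric spaces, Ann. of Math. 185 (2017).
\bibitem{BS} A. Bobenko and B. Springborn, Variational principles for circle patterns and Koebe's theorem, Trans. Amer. Math. Soc. 356 (2004).
\bibitem{BW} F. Bonsante and M. Wolf, Projective rigidity of circle packings, arXiv:2307.08972.
\bibitem{BC} M. Bridgeman and R. Canary, From the boundary of the convex core to the conformal boundary, Geom. Dedicata 96 (2003).
\bibitem{CT} J.-M. Combes and L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators, Comm. Math. Phys. 34 (1973).
\bibitem{DE} F. David and B. Eynard, Planar maps, circle patterns and 2d gravity, arXiv:1307.3123.
\bibitem{DoE} A. Douady and C. Earle, Conformally natural extension of homeomorphisms of the circle, Acta Math. 157 (1986).
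\bibitem{EM} D. Epstein and A. Marden, Convex hulls in hyperbolic space, a theorem of Sullivan, and measured pleated surfaces, London Math. Soc. Lecture Note Ser. 111 (1987).
\bibitem{EMM} D. Epstein, A. Marden and V. Markovic, Convex regions in the plane and their domes, Proc. London Math. Soc. 92 (2006).
\bibitem{HKZ} H. Hedenmalm, B. Korenblum and K. Zhu, {\em Theory of Bergman spaces}, Springer, 2000.
\bibitem{KMT} S. Kojima, S. Mizushima and S. P. Tan, Circle packings on surfaces with projective structures, J. Differential Geom. 63 (2003).
\bibitem{KP} R. Kulkarni and U. Pinkall, A canonical metric for M\"obius structures and its applications, Math. Z. 216 (1994).
\bibitem{L1} W. Y. Lam, Quadratic differentials and circle patterns on complex projective tori, Geom. Topol. 25 (2021).
\bibitem{L2} W. Y. Lam, Infinite circle patterns in the Weil--Petersson class, arXiv:2603.09639.
\bibitem{Le} G. Leibon, Characterizing the Delaunay decompositions of compact hyperbolic surfaces, Geom. Topol. 6 (2002).
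\bibitem{LX} S. Li and X. Xiang, Projective circle packings in a prescribed conformal class, arXiv:2612.20434.
\bibitem{Ri} I. Rivin, A characterization of ideal polyhedra in hyperbolic 3-space, Ann. of Math. 143 (1996).
\bibitem{SW} K. Scannell and M. Wolf, The grafting map of Teichm\"uller space, J. Amer. Math. Soc. 15 (2002).
\bibitem{S1} J.-M. Schlenker, Projective rigidity of circle patterns and polyhedral surfaces in hyperbolic ends, arXiv:2508.15339.
\bibitem{S2} J.-M. Schlenker, On the Weyl problem for complete surfaces in the hyperbolic and anti-de Sitter spaces, arXiv:2012.14754.
\bibitem{S3} J.-M. Schlenker, Equivariant isometric immersions of surfaces in hyperbolic space, arXiv:2609.32300.
\bibitem{SY} J.-M. Schlenker and A. Yarmola, Properness for circle packings and Delaunay circle patterns on complex projective structures, arXiv:1806.05254.
\bibitem{Sc} P. Scott, Subgroups of surface groups are almost geometric, J. London Math. Soc. 17 (1978).
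\bibitem{Se} K. Seip, Beurling type density theorems in the unit disk, Invent. Math. 113 (1993).
\end{thebibliography}

\end{document}
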